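\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Mod}{Mod}
\newcommand{\CC}{\mathcal C}
\newcommand{\PML}{\mathcal{PML}}

\begin{document}
\begin{abstract}
We determine the exponential decay rate of the probability that a symmetric random walk on the Torelli group, or on any other subgroup of the mapping class group, is not pseudo-Anosov. The rate is the norm of the Markov operator on the set of simple closed curves. No moment condition is needed, and for finitely supported walks we find the probability at even times up to a polynomial factor. We also compute the growth rate of the non-pseudo-Anosov elements in word-metric balls.
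\end{abstract}
\title{The Exact Rate of Genericity of Pseudo-Anosovs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $\Sigma$ be a connected oriented surface of finite type whose pants decompositions have $\xi\ge2$ curves, for instance a closed surface of genus at least $2$. By the Nielsen--Thurston classification, an element of the mapping class group $\Mod=\Mod(\Sigma)$ fails to be pseudo-Anosov exactly when it has finite order or preserves a multicurve. Such elements are known to be rare. The purpose of this paper is to say exactly how rare they are.

Rivin \cite{Rivin} and Kowalski \cite{Kowalski} proved that a random word in generators of $\Mod$ fails to be pseudo-Anosov with probability $O(c^n)$ for some $c<1$, where $n$ is the length of the word. Malestein and Souto \cite{MS}, and independently Lubotzky and Meiri \cite{LM}, did the same for the Torelli group. Maher \cite{Maher} extended this to finitely supported walks on all non-elementary subgroups, and exponential bounds without moment conditions are due to Gou\"ezel \cite{Gouezel} and Choi \cite{ChoiRW}. These results do not identify the best $c$.

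To state our theorem we need some notation. Let $\mu$ be a symmetric probability measure on $\Mod$, let $w_n$ be a product of $n$ independent elements with law $\mu$, and let $P_n$ be the probability that $w_n$ is pseudo-Anosov. Let $\CC$ be the set of \emph{curves}, that is, isotopy classes of essential non-peripheral simple closed curves. We write $\rho$ for the norm of the Markov operator
$$f\longmapsto\sum_u\mu(u)f(u^{-1}\,\cdot\,)\qquad\text{on }\ell^2(\CC).$$

\begin{theorem}\label{thm:main}
There is $k=k(\Sigma)$ such that for every finitely supported symmetric probability measure $\mu$ on $\Mod(\Sigma)$ there is $C>0$ with
$$C^{-1}n^{-k}\rho^n\ \le\ 1-P_n\ \le\ Cn^k\rho^n .$$
The upper bound holds for all $n\ge1$ and the lower bound for all even $n\ge 2$.
\end{theorem}

Suppose that the group generated by the support of $\mu$ contains two independent pseudo-Anosovs, as the Torelli group does. It then has a free subgroup of rank two whose nontrivial elements are pseudo-Anosov. This subgroup acts freely on $\CC$, so $\ell^2(\CC)$ has no almost invariant vectors and $\rho<1$. Thus, for any finite symmetric generating set of the Torelli group, the estimate $1-P_n=O(c^n)$ of \cite[Theorem 1.1]{MS} is true for every $c>\rho$ and false for every $c<\rho$.

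The spectral theorem, applied to the basis vectors of $\ell^2(\CC)$, gives
\begin{equation}\label{eq:rho}
\rho=\sup_{\gamma\in\CC}\ \lim_{n\to\infty}\mathbb P(w_{2n}\gamma=\gamma)^{1/2n}.
\end{equation}
On the exponential scale, then, all the ways of not being pseudo-Anosov together are no more likely than fixing one curve chosen in advance.

\begin{remark}
The closest earlier result that we know is the large deviation principle for translation length of Boulanger, Mathieu, Sert and Sisto \cite{BMSS}. For boundedly supported walks it bounds $1-P_n$ from above in terms of the value at $0$ of an abstractly defined rate function. It does not identify that value with $-\log\rho$, and it gives no lower bound for $1-P_n$.
\end{remark}

\begin{remark}
A polynomial factor is needed in the lower bound. For simple random walk on a free subgroup as above, $1-P_n$ is the return probability, which has order $n^{-3/2}\rho^n$ for even $n$. We do not know whether the factor $n^k$ can be dropped from the upper bound, so the single value $c=\rho$ is left undecided.
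\end{remark}

Here is an outline of the proof. Cut a word into blocks, and suppose that each block carries a curve which can be guessed from the later blocks to a curve which can be guessed from the earlier ones. We show by an entropy argument that such words have probability at most $\rho^n$ times the number of guesses. We then use acylindricity and the centroids of Behrstock and Minsky \cite{BM} to cut every non-pseudo-Anosov word into boundedly many blocks of this kind and boundedly many single letters, with polynomially many guesses. The lower bound comes from a version of the rapid decay inequality for $\ell^2(\CC)$.

The entropy argument has two further applications. The first removes every assumption on $\mu$ except symmetry.

\begin{theorem}\label{thm:general}
For every symmetric probability measure $\mu$ on $\Mod(\Sigma)$,
$$\limsup_{n\to\infty}\,(1-P_n)^{1/n}=\lim_{n\to\infty}(1-P_{2n})^{1/2n}=\rho .$$
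\end{theorem}

The second counts elements instead of words. Let $G<\Mod$ have a finite symmetric generating set $S$, and let $B_n$ be the ball of radius $n$ in the associated word metric. For $H<G$ put $\omega(H)=\limsup\frac1n\log|H\cap B_n|$, and let $G_\gamma$ be the stabilizer in $G$ of a curve $\gamma$.

\begin{theorem}\label{thm:balls}
Suppose that $G$ contains a reducible element of infinite order, and let $N_n$ be the number of elements of $B_n$ which are not pseudo-Anosov. Then
$$\lim_{n\to\infty}\frac1n\log N_n=\max\Big\{\frac{\omega(G)}2,\ \sup_{\gamma\in\CC}\omega(G_\gamma)\Big\}.$$
\end{theorem}

This applies to every finite generating set of $\Mod$, and of the Torelli group in genus at least $3$. Genericity of pseudo-Anosovs in balls is due to Choi \cite{Choi1,Choi2}, and Ding and Yang \cite{DY} recently proved for non-elementary $G$ that $\limsup\frac1n\log N_n<\omega(G)$. Theorem \ref{thm:balls} identifies the size of this gap. For the Teichm\"uller metric, the growth exponents of the periodic and reducible elements of $\Mod$ were studied by Dowdall and Masur \cite{DM}.

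\section{Some Preliminaries}
We fix a curve $o$ and a word length $|\cdot|$ on $\Mod$. Unless we say otherwise, \emph{bounded} and \emph{close} refer to constants depending only on $\Sigma$ and on such fixed choices. The letter $C$ denotes a constant which may change from line to line.

\subsection{Operator norms}
A \emph{weight} is a summable function $\nu:\Mod\to[0,\infty)$. For a countable $\Mod$-set $X$, let $\|\nu\|_X$ be the norm of $f\mapsto\sum_u\nu(u)f(u^{-1}\cdot)$ on $\ell^2(X)$. If $X$ is a point, this is the total mass $\|\nu\|_1$. Since $\mu$ is symmetric, $\|\mu^{*n}\|_\CC=\rho^n$, and $0<\rho\le1$.

Let $\mathcal X$ be the set of ordered pairs of curves which fill $\Sigma$. Replacing a function on $\mathcal X$ by its $\ell^2$-norm along the fibers of the first projection and applying Cauchy--Schwarz, we get
\begin{equation}\label{eq:herz}
\|\nu\|_{\mathcal X}\le\|\nu\|_\CC .
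\end{equation}
Stabilizers in $\mathcal X$ are finite, so $\ell^2(\mathcal X)$ embeds in a multiple of the regular representation. The rapid decay property \cite[Theorem 1.1]{BM} therefore gives a constant $e$ such that
\begin{equation}\label{eq:rd}
\|\nu\|_{\mathcal X}\le C(1+D)^e\|\nu\|_2\qquad\text{if $\nu$ is supported in }\{|u|\le D\}.
\end{equation}

\subsection{The curve graph}
Let $d$ be the distance in the curve graph and let $(a\cdot b)_p=\frac12\big(d(p,a)+d(p,b)-d(a,b)\big)$. The curve graph is hyperbolic and pseudo-Anosovs act on it loxodromically \cite{MM1}. We choose $\delta$ so that geodesics from $p$ to $a$ and to $b$ stay $\delta$-close up to time $(a\cdot b)_p$, and so that $(a\cdot c)_p\ge\min\{(a\cdot b)_p,(b\cdot c)_p\}-\delta$.

The action of $\Mod$ is acylindrical \cite{Bowditch}: for every $c$ there are $R$ and $N$ such that, given two points at distance at least $R$, at most $N$ elements move both by at most $c$.

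A reducible element moves some curve by at most $1$, and there are finitely many conjugacy classes of periodic elements \cite[Chapter 7]{FM}. Hence there is $c_0$ such that
\begin{equation}\label{eq:fix}
\text{if $w$ is not pseudo-Anosov, then $d(z,wz)\le c_0$ for some curve $z$.}
\end{equation}

Any two curves are joined by a tight geodesic \cite{MM2}. Let $T_r(a,b)$ be the set of curves which are at distance at least $2r$ from $a$ and from $b$ and lie on a tight geodesic from the $r$-ball about $a$ to the $r$-ball about $b$. For large $r$, each of them is within $2\delta$ of a vertex of a fixed geodesic $[a,b]$, and each vertex accounts for boundedly many of them by \cite[Theorem 1.2]{Bowditch}; see also \cite[Theorem 6.2]{Webb}. So there is $K_1\geq1$ such that
\begin{equation}\label{eq:tight}
|T_r(a,b)|\le K_1\,d(a,b)\qquad\text{for all large $r$ and all }a,b .
\end{equation}

\subsection{Subsurface projections}
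A \emph{domain} is an isotopy class of essential connected subsurfaces other than pairs of pants. Annuli and $\Sigma$ itself are allowed. We write $Y\subseteq W$ if $Y$ is nested in $W$; an annulus parallel to the boundary of a non-annular $W$ is regarded as disjoint from $W$. A curve or multicurve \emph{cuts} $Y$ if it cannot be isotoped off $Y$, and it then has a projection to the curve graph $\CC(Y)$.

We project $x\in\Mod$ to $\CC(Y)$ by projecting $x\mathfrak m$, where $\mathfrak m$ is a fixed marking with $o$ in its base. We write $d_Y(x,y)$ for the diameter of the union of two projections, $[x,y]_Y$ for a geodesic between them, and $x\approx_Yy$ if they are close. A curve $\gamma$ is \emph{$K$-short at $x$} if $d_Y(x,\gamma)\le K$ for all $Y$ cut by $\gamma$. The \emph{hull} $H_K(x,y)$ is the set of $m\in\Mod$ which, for every $Y$, project within $K$ of some geodesic $[x,y]_Y$. We use the following facts.

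\begin{enumerate}
\item[(P1)] The graphs $\CC(Y)$ are uniformly hyperbolic and the projections are equivariant. Disjoint curves which cut $Y$ have close projections. Given a domain $W$ and $x,y\in\Mod$, there is $h$ supported in $W$ with $hx\approx_Yy$ for all $Y\subseteq W$, because such mapping classes have finitely many orbits of markings of $W$. See \cite{MM1,MM2}.
\item[(P2)] For each $K$, only finitely many $x$ satisfy $d_Y(1,x)\le K$ for all $Y$, and only finitely many curves are $K$-short at $1$. Every curve is $K$-short at $1$ for some $K$. For $K$ above a fixed threshold and any $x,y$, only finitely many $Y$ have $d_Y(x,y)>K$. These are consequences of the distance formula \cite{MM2}.
\item[(P3)] There is $M$ such that, if $d_Y(x,y)>M$ and $\partial Y$ cuts $Z$, then $\partial Y$ projects within $M$ of $[x,y]_Z$. If moreover $Y\subsetneq Z$, then some vertex of $[x,y]_Z$ does not cut $Y$, and it is within $M$ of the projection of $\partial Y$. This combines the bounded geodesic image theorem \cite{MM2} with Behrstock's inequality \cite{Behrstock}.
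\item[(P4)] Any $x,y,z\in\Mod$ have a \emph{centroid} $\kappa(x,y,z)\in\Mod$ which, in every $\CC(Y)$, is close to all three sides of the triangle $x,y,z$. For each $K$ there is $C_K$ such that every hull $H_K(1,y)$ consists of elements of length at most $C_K(|y|+1)$ and, for each $D\ge1$, has at most $C_KD^\xi$ elements of length at most $D$. See \cite[Sections 2--4]{BM}.
\end{enumerate}

We take $M$ larger than the diameter of any single projection. We abbreviate $H=H_{K_0}$, with $K_0$ so large that $\kappa(x,y,z)$ always lies in $H(x,y)\cap H(y,z)\cap H(x,z)$.

\section{An Inequality From Two Readings of a Word}
The following lemma is the source of all our upper bounds. Its proof compares reading a word from the left with reading it from the right. Averaging over the two directions of time is a familiar device for reversible Markov chains; see for instance Peyre's proof of the Varopoulos--Carne bound \cite{Peyre}.

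\begin{lemma}\label{lem:key}
Let $E\subset\Mod^k$. For $1\le i\le k$, let $\nu_i$ be a weight, $X_i$ a countable $\Mod$-set, and $\theta_i>0$. Suppose that each $u=(u_1,\dots,u_k)\in E$ comes with nonempty finite sets $A_i^-,A_i^+\subset X_i$, where $A_i^-$ depends only on $u_1,\dots,u_{i-1}$, where $A_i^+$ depends only on $u_{i+1},\dots,u_k$, and where
$$|A_i^-\cap u_iA_i^+|\ge\theta_i\sqrt{|A_i^-|\,|A_i^+|}.$$
Then
$$\sum_{u\in E}\ \prod_i\nu_i(u_i)\ \le\ \prod_i\theta_i^{-1}\|\nu_i\|_{X_i}.$$
\end{lemma}

\begin{proof}
We may assume that $E$ is finite and nonempty and that all terms on the left are positive. Call their sum $Z$. Choose $u\in E$ with probability $Z^{-1}\prod\nu_i(u_i)$, then choose the points $y_i\in A_i^-\cap u_iA_i^+$ uniformly and independently, and put $y_i'=u_i^{-1}y_i$. The law of $(u,y)$ is
$$Q(u,y)=\frac1Z\prod_i\frac{\nu_i(u_i)}{|A_i^-\cap u_iA_i^+|}.$$
Let $q_i$, $a_i$ and $b_i$ be the laws of $(u_i,y_i)$, of $y_i$ and of $y_i'$. On the support of $Q$ define
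$$R^-(u,y)=\prod_i\frac1{|A_i^-|}\frac{q_i(u_i,y_i)}{a_i(y_i)},\qquad
R^+(u,y)=\prod_i\frac1{|A_i^+|}\frac{q_i(u_i,y_i)}{b_i(y_i')}.$$
Then $R^-(u,y)$ is the probability of obtaining $(u,y)$ by the following procedure, which is aborted if a step is undefined. For $i=1,\dots,k$ in turn, choose $y_i$ uniformly in $A_i^-$, and then choose $u_i$ according to $q_i$ conditioned on $y_i$. Likewise $R^+$ arises by choosing, for $i=k,\dots,1$, first $y_i'$ uniformly in $A_i^+$ and then $u_i$ according to $q_i$ conditioned on $y_i'$. So $R^-$ and $R^+$ have total mass at most $1$, and Jensen's inequality gives $\mathbb E_Q\log(R^\pm/Q)\le0$. By hypothesis,
$$\frac{\sqrt{R^-R^+}}Q\ \ge\ Z\prod_i\frac{\theta_i\,q_i(u_i,y_i)}{\nu_i(u_i)\sqrt{a_i(y_i)b_i(y_i')}}.$$
Taking the expectation of the logarithm and using Jensen's inequality again, we obtain
\begin{align*}
\log Z+\sum_i\log\theta_i&\le\sum_i\mathbb E_Q\log\frac{\nu_i(u_i)\sqrt{a_i(y_i)b_i(y_i')}}{q_i(u_i,y_i)}\\
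&\le\sum_i\log\sum_{v\in\Mod,\ y\in X_i}\nu_i(v)\sqrt{a_i(y)}\sqrt{b_i(v^{-1}y)}.
\end{align*}
The inner sum is at most $\|\nu_i\|_{X_i}$, since $\sqrt{a_i}$ and $\sqrt{b_i}$ are unit vectors.
\end{proof}

If nothing is known about the coordinate $u_i$, we can take $X_i$ to be a point and $\theta_i=1$. That coordinate then contributes the factor $\|\nu_i\|_1$.

\section{Cutting Up a Word Which Is Not Pseudo-Anosov}
In this section we show that non-pseudo-Anosov words satisfy the hypothesis of Lemma \ref{lem:key}. If $w$ is not pseudo-Anosov, it folds the geodesic $[o,wo]$ at its midpoint. Our first lemma says that a suffix of $w$ which sees the fold nearly determines the complementary prefix. The second deals with the part of the word near the fold.

\begin{lemma}\label{lem:fold}
There is $R>0$ such that, for every $v\in\Mod$, the set
$$U(v)=\big\{u:\ uv\text{ is not pseudo-Anosov and }(uo\cdot uvo)_o\le\tfrac12d(o,uvo)-R\big\}$$
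has at most $C(|v|+1)$ elements.
\end{lemma}

\begin{proof}
In this proof the constants implicit in ``close'' do not depend on $R$. Fix a geodesic $\sigma$ from $vo$ to $o$. Given $u\in U(v)$, put $w=vu$, $q=u^{-1}o$ and $\ell=d(o,uvo)$. Then $w$ is not pseudo-Anosov, $wq=vo$ and $d(q,wq)=\ell$. The inequality defining $U(v)$ says that $(o\cdot q)_{vo}\ge\ell/2+R$. Hence $2R\le\ell\le2d(o,vo)$, and a geodesic $\alpha$ from $wq$ to $q$ has $\alpha(s)$ close to $\sigma(s)$ for $s\le\ell/2+R$.

Take $z$ as in \eqref{eq:fix}. Since $|d(z,q)-d(z,wq)|\le c_0$, both $(z\cdot wq)_q$ and $(z\cdot q)_{wq}$ are within $c_0$ of $\ell/2$. So for $s\le\ell/2$, the point $\alpha(\ell-s)$ is close to $[q,z]$ and at distance $s$ from $q$, while $\alpha(s)$ is close to $[wq,z]$ and at distance $s$ from $wq$. As $wz$ is close to $z$, it follows that $w\alpha(\ell-s)$ is close to $\alpha(s)$.

Thus $w$ takes $\sigma(\ell/2)$ close to itself and takes $\sigma(\ell/2+R)$ close to $\sigma(\ell/2-R)$. If $R$ is large, acylindricity leaves boundedly many possibilities for $w$, and so for $u$, once $\ell$ is given. There are at most $C(|v|+1)$ values of $\ell$.
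\end{proof}

\begin{lemma}\label{lem:hull}
There is $K_2$ with the following property. For every $R'$ there is $N$ such that, if $m_1,\dots,m_N\in H(x,y)$ and $d(m_io,m_jo)\le R'$ for all $i,j$, then some curve is $K_2$-short at both $m_i$ and $m_j$ for some $i\ne j$.
\end{lemma}

\begin{proof}
Call $m\in H(x,y)$ \emph{interior} to a domain $Y\ne\Sigma$ if $d_Y(x,m)$ and $d_Y(m,y)$ both exceed $M$. In this case, whenever $\partial Y$ cuts $Z$, it is close to both $[x,m]_Z$ and $[m,y]_Z$ by (P3). Since $m$ is close to $[x,y]_Z$, this forces $\partial Y\approx_Zm$. We can therefore choose $K_2$ so that the components of $\partial Y$ are $K_2$-short at every $m$ interior to $Y$, and also so that $mo$ is $K_2$-short at $m$ for all $m$.

Suppose that the conclusion fails for $m_1,\dots,m_N$. We must bound $N$ in terms of $R'$. The $m_i$ are distinct, and at most one of them is interior to any given $Y\neq\Sigma$. Choose $K\ge2M$, depending only on $R'$, so that the whole family has diameter at most $K$ in $\CC(\Sigma)$, and so that $d_Y(m,m')>K$ implies $d_Y(x,y)>M$ for $m,m'\in H(x,y)$. Sorting points into those within $M$ of $x$, those within $M$ of $y$ and the interior one, we see:

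\smallskip
$(*)$ For any $Y\ne\Sigma$, any subfamily has a further subfamily, of at least a third of its size, with diameter at most $K$ in $\CC(Y)$.
\smallskip

We claim that there are constants $a_j>0$, depending only on $K$, with the following property. If $W$ has complexity at most $j$ and a subfamily $\mathcal M$ has diameter at most $K$ in $\CC(W)$, then some subset of $\mathcal M$ of size at least $a_j|\mathcal M|$ has diameter at most $K$ in $\CC(Y)$ for every $Y\subseteq W$. Here annuli have complexity $0$, and $a_0=1$.

For the inductive step fix a geodesic $[x,y]_W$. Suppose that $Y\subsetneq W$ and $d_Y(m,m')>K$ for some $m,m'\in\mathcal M$. By (P3), $\partial Y$ is within $M$ of $[m,m']_W$, and also within $M$ of a vertex $v$ of $[x,y]_W$ which does not cut $Y$. Thus $v$ lies within a distance of $\mathcal M$ depending only on $K$, and so the number of possible vertices $v$ is bounded in terms of $K$. The domain $Y$ is the annulus about $v$ or is nested in a component of $W\setminus v$. Hence all such $Y$ are nested in members of a list $W_1,\dots,W_l\subsetneq W$, with $l\le l_0(K)$. Apply $(*)$ and then the inductive hypothesis to $W_1,\dots,W_l$ in turn. This proves the claim with $a_j=(a_{j-1}/3)^{l_0}$.

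For $W=\Sigma$ we get at least $a_\xi N$ distinct elements with diameter at most $K$ in every $\CC(Y)$. By (P2), their number is bounded in terms of $K$.
\end{proof}

From now on \emph{short} means $K_2$-short. For $v\in\Mod$ define
$$\Lambda(v)=\{u^{-1}o:u\in U(v)\}\ \cup\ \{\gamma\in\CC:\gamma\text{ is short at some point of }H(1,v)\}.$$
Then $o\in\Lambda(v)$, and Lemma \ref{lem:fold}, (P2) and (P4) give
\begin{equation}\label{eq:lambda}
|\Lambda(v)|\le C(|v|+1)^\xi .
\end{equation}
For a word $(g_1,\dots,g_n)\in\Mod^n$ we always write $x_t=g_1\cdots g_t$. The \emph{block} $[s,t]$ is the subword $(g_{s+1},\dots,g_t)$, which may be empty. We call it \emph{predictable} if
$$\Lambda(x_s^{-1})\ \cap\ (x_s^{-1}x_t)\,\Lambda(x_t^{-1}x_n)\ne\emptyset .$$

\begin{theorem}\label{thm:cut}
There is $k_0=k_0(\Sigma)$ such that every word whose product is not pseudo-Anosov can be cut into at most $k_0$ blocks, each of which is predictable or is a single letter.
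\end{theorem}

\begin{proof}
Put $w=x_n$, $\ell=d(o,wo)$ and $\pi(t)=(x_to\cdot wo)_o\in[0,\ell]$, so that $\pi(0)=0$ and $\pi(n)=\ell$.

\medskip
\noindent{\bf The two ends.} If $\ell<2R$, set $t_-=-1$ and $t_+=n+1$; there are no end blocks in this case. Otherwise let $t_-$ be the last time with $\pi(t_-)\le\ell/2-R$, and let $t_+$ be the first later time with $\pi(t_+)\ge\ell/2+R$.

We have $x_{t_-}\in U(x_{t_-}^{-1}w)$, so $o\in\Lambda(1)\cap x_{t_-}\Lambda(x_{t_-}^{-1}w)$ and the block $[0,t_-]$ is predictable. Next let $u=x_{t_+}^{-1}w$. Then $w^{-1}=u^{-1}x_{t_+}^{-1}$ and
$$(u^{-1}o\cdot w^{-1}o)_o=\ell-\pi(t_+)\le\ell/2-R.$$
So $u^{-1}\in U(x_{t_+}^{-1})$. Hence $uo\in\Lambda(x_{t_+}^{-1})\cap u\Lambda(1)$, and the block $[t_+,n]$ is predictable.

\medskip
\noindent{\bf The middle.} For $t_-<t<t_+$ we have $|\pi(t)-\ell/2|<R$. Put $m_t=\kappa(1,x_t,w)\in H(1,w)$. The curve $m_to$ is close to the point of $[o,wo]$ at distance $\pi(t)$ from $o$. So these curves form a set of diameter at most some $R'=R'(\Sigma)$.

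Let $s_1=t_-+1$. As long as $s_j<t_+$, let $t_j$ be the last time in $[s_j,t_+)$ such that some curve $\beta_j$ is short at both $m_{s_j}$ and $m_{t_j}$, and put $s_{j+1}=t_j+1$. No two of the $m_{s_j}$ share a short curve, so by Lemma \ref{lem:hull} the process ends after fewer than $N=N(R')$ steps. Since $m_{s_j}\in H(1,x_{s_j})$ and $m_{t_j}\in H(x_{t_j},w)$, we have
$$x_{s_j}^{-1}\beta_j\in\Lambda(x_{s_j}^{-1}),\qquad x_{t_j}^{-1}\beta_j\in\Lambda(x_{t_j}^{-1}w).$$
Thus each block $[s_j,t_j]$ is predictable. Consecutive blocks among those constructed are separated by one letter, so we may take $k_0=2N+3$.
\end{proof}

\section{The Probability of Not Being Pseudo-Anosov}
The upper bound in Theorem \ref{thm:main} will follow at once from the last two sections. For the lower bound we adapt to $\ell^2(\CC)$ the argument which derives rapid decay from centroids \cite{DS,BM}. This requires one more lemma. Fix representatives of the finitely many $\Mod$-orbits of curves, and for each curve $\gamma$ choose $p(\gamma)\in\Mod$ taking one of them to $\gamma$. Then $p(\gamma)\approx_Y\gamma$ whenever $\gamma$ cuts $Y$.

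\begin{lemma}\label{lem:decomp}
There are a constant $K$ and a finite set $F_0\subset\CC$ such that for all $u\in\Mod$ and $\gamma\in\CC$ one can find
$$a\in H_K(1,u)\cap H_K(1,p(\gamma)),\qquad b\in H_K(1,u^{-1})\cap H_K(1,p(u^{-1}\gamma))$$
for which $a^{-1}ub$ fixes both $a^{-1}\gamma$ and some curve of $F_0$.
\end{lemma}

\begin{proof}
Let $a=\kappa(1,u,p(\gamma))$ and $a'=\kappa(1,u,u\,p(u^{-1}\gamma))$. It suffices to find $h\in\Mod$ such that $ha\approx_Za'$ for all $Z$, and such that $h$ fixes $\gamma$ and a curve which is $K'$-short at $a$ for a bounded $K'$. Indeed, we can then take $b=u^{-1}ha$, so that $a^{-1}ub=a^{-1}ha$, and let $F_0$ be the set of curves which are $K'$-short at $1$.

If $\gamma$ cuts $Y$, then $p(\gamma)\approx_Y\gamma\approx_Yu\,p(u^{-1}\gamma)$, and so $a\approx_Ya'$. Hence, for a large enough constant $M'\ge M$, the set $\mathcal Y=\{Y:d_Y(a,a')>M'\}$ is finite and $\gamma$ cuts none of its members. If $\mathcal Y$ is empty, take $h=1$.

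Otherwise, starting from $\mathcal Y$, repeatedly replace two domains which are not disjoint by the domain that they fill. This ends with disjoint domains $W_1,\dots,W_l$, none of them cut by $\gamma$, such that each $Y\in\mathcal Y$ is nested in some $W_i$. Let $\Delta$ be the nonempty multicurve formed by their boundaries. It cuts no $Y\in\mathcal Y$ and is disjoint from each $\partial Y$.

Suppose that $\Delta$ cuts a domain $Z$. Every curve of $\Delta$ is homotopic into the union of the geodesic representatives of the $\partial Y$, so $\partial Y$ cuts $Z$ for some $Y\in\mathcal Y$. Also $Z\notin\mathcal Y$. Therefore (P1) and (P3) give
\begin{equation}\label{eq:delta}
\Delta\approx_Z\partial Y\approx_Za\approx_Za' .
\end{equation}
In particular the curves of $\Delta$ are $K'$-short at $a$ for a bounded $K'$.

By (P1), there is a product $h$ of mapping classes supported in the $W_i$ and of Dehn twists about curves of $\Delta$ such that $ha\approx_Za'$ whenever $Z$ is nested in some $W_i$ or is an annulus about a curve of $\Delta$. This $h$ fixes $\gamma$ and each curve of $\Delta$. If $\Delta$ cuts $Z$, then \eqref{eq:delta}, applied to $h^{-1}Z$ and to $Z$, gives $ha\approx_Z\Delta\approx_Za'$. Any remaining $Z$ is disjoint from the support of $h$, is not an annulus about a curve of $\Delta$, and is not in $\mathcal Y$. For such $Z$ we have $ha\approx_Za\approx_Za'$.
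\end{proof}

\begin{named}{Theorem \ref{thm:main}}
There is $k=k(\Sigma)$ such that for every finitely supported symmetric probability measure $\mu$ on $\Mod(\Sigma)$ there is $C>0$ with
$$C^{-1}n^{-k}\rho^n\ \le\ 1-P_n\ \le\ Cn^k\rho^n .$$
The upper bound holds for all $n\ge1$ and the lower bound for all even $n\ge2$.
\end{named}

\begin{proof}
In this proof $C$ may depend on $\mu$.

\medskip
\noindent{\bf The upper bound.} There are at most $Cn^{k_0}$ ways to choose the cuts in Theorem \ref{thm:cut} and to declare which blocks are single letters and which are predictable. Fix one. Apply Lemma \ref{lem:key} to the set of tuples of block products which occur, with $\nu_i=\mu^{*n_i}$, where $n_i$ is the length of the $i$th block. For a single letter let $X_i$ be a point. For a predictable block $[s,t]$ take
$$X_i=\CC,\qquad A_i^-=\Lambda(x_s^{-1}),\qquad A_i^+=\Lambda(x_t^{-1}x_n).$$
By \eqref{eq:lambda} we may take $\theta_i^{-1}=Cn^\xi$. The predictable blocks have total length at least $n-k_0$. Hence
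$$1-P_n\le Cn^{k_0}(Cn^\xi)^{k_0}\rho^{\,n-k_0}.$$

\medskip
\noindent{\bf The lower bound.} Let $\nu=\mu^{*n}$, and let $K$ and $F_0$ be as in Lemma \ref{lem:decomp}. By (P4) there are $D\le Cn$ and $V\le Cn^\xi$ with two properties: the elements of $H_K(1,u^{\pm1})$ have length at most $D$ whenever $\nu(u)>0$, and no hull $H_K(1,y)$ has more than $V$ elements of length at most $D$.

Let $f,f'\ge0$ be unit vectors in $\ell^2(\CC)$. For $a\in\Mod$ and $\eta\in\CC$, put $\phi(a,\eta)=f(a\eta)$ if $|a|\le D$ and $a\in H_K(1,p(a\eta))$, and $\phi(a,\eta)=0$ otherwise. Define $\phi'$ from $f'$ in the same way. Each value of $f$ or $f'$ is used at most $V$ times, so $\|\phi\|_2^2\le V$ and $\|\phi'\|_2^2\le V$. For $\beta\in F_0$ put
$$\Psi_\beta(a,b)=\nu\{u:\ a\in H_K(1,u),\ b\in H_K(1,u^{-1}),\ ub\beta=a\beta\}.$$
In Lemma \ref{lem:decomp}, the curve $\eta=a^{-1}\gamma$ satisfies $a\eta=\gamma$ and $b\eta=u^{-1}\gamma$. That lemma and Cauchy--Schwarz therefore give
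$$\sum_{u,\gamma}\nu(u)f(\gamma)f'(u^{-1}\gamma)\le\sum_{\beta\in F_0}\ \sum_{a,b,\eta}\Psi_\beta(a,b)\,\phi(a,\eta)\,\phi'(b,\eta)\le V\sum_{\beta\in F_0}\|\Psi_\beta\|_2 .$$
If $u$ and $u'$ both contribute to $\Psi_\beta(a,b)$, then $u^{-1}u'$ fixes the curve $b\beta$. Moreover, a given $u$ contributes for at most $V^2$ pairs $(a,b)$. When $u$ and $u'$ are independent with law $\nu$, the element $u^{-1}u'$ has law $\mu^{*2n}$. So $\|\Psi_\beta\|_2^2\le V^2(1-P_{2n})$. Taking the supremum over $f$ and $f'$, we conclude that
$$\rho^n\le|F_0|\,V^2\,(1-P_{2n})^{1/2},$$
that is, $1-P_{2n}\ge C^{-1}n^{-4\xi}\rho^{2n}$.
\end{proof}

\section{Further Results}
We turn to Theorems \ref{thm:general} and \ref{thm:balls}. When the letters are unbounded, \eqref{eq:lambda} no longer controls the number of guesses. We will instead cut words into many blocks of a fixed length $L$, at a cost per block which does not depend on $L$.

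\subsection{Balanced words}
For a word of length $n$ put $\zeta_t^-=x_t^{-1}o$ and $\zeta_t^+=x_t^{-1}x_no$. With $c_1=c_0+\delta$, call the word \emph{balanced} if
$$(\zeta_t^-\cdot\zeta_t^+)_o\ge\tfrac12\min\{d(o,\zeta_t^-),d(o,\zeta_t^+)\}-c_1\qquad\text{for all }0\le t\le n.$$
As in \cite{BMSS}, we make use of cyclic permutations.

\begin{lemma}\label{lem:balanced}
If the product of a word is not pseudo-Anosov, then one of its cyclic permutations is balanced.
\end{lemma}

\begin{proof}
Let $w=x_n$ and extend the word periodically, so that $x_{t+n}=wx_t$. Take $z$ as in \eqref{eq:fix} and put $f(t)=d(z,x_to)$. Then $|f(t+n)-f(t)|\le c_0$. Let $j$ minimize $f$ on $\{0,\dots,n-1\}$. For $j\le t\le j+n$ and $i\in\{j,j+n\}$ we have $f(t)\ge f(i)-2c_0$, which means that
$$(z\cdot x_io)_{x_to}\ge\tfrac12d(x_to,x_io)-c_0 .$$
By hyperbolicity, $(g_{j+1},\dots,g_{j+n})$ is balanced.
\end{proof}

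The next lemma is a variant of the construction behind property A and finite asymptotic dimension for the curve graph \cite{Kida,BF}.

\begin{lemma}\label{lem:overlap}
There is $\theta\in(0,1]$ such that, for every large integer $r$, one can assign a finite set $A_r(\zeta)\subset\mathcal X$ to each curve $\zeta$ so that the following holds. If $d(o,uo)\le r$ and $(\zeta\cdot u\zeta')_o\ge30r$, then
$$|A_r(\zeta)\cap uA_r(\zeta')|\ge\theta\sqrt{|A_r(\zeta)|\,|A_r(\zeta')|}>0 .$$
\end{lemma}

\begin{proof}
Only curves with $d(o,\zeta)\ge20r$ matter. For these, let $b(\zeta)$ be the vertex at distance $20r$ from $o$ on a chosen geodesic to $\zeta$. Put $A_r(\zeta)=\mathcal X\cap T_{2r}(o,b(\zeta))^2$. By \eqref{eq:tight} this set has at most $(20K_1r)^2$ elements.

Under the hypothesis, hyperbolicity gives $d(b(\zeta),ub(\zeta'))\le r+C\le2r$. Let $v_0,\dots,v_{20r}$ be a tight geodesic from $o$ to $b(\zeta)$. For $6r\le i\le14r$, the curve $v_i$ lies in both $T_{2r}(o,b(\zeta))$ and $T_{2r}(uo,ub(\zeta'))$. Curves at distance at least $3$ fill $\Sigma$, so these vertices give at least $r^2$ elements of $A_r(\zeta)\cap uA_r(\zeta')$. Take $\theta=(20K_1)^{-2}$.
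\end{proof}

Suppose that a finite set $F\subset\CC$ and integers $L$ and $r$ are given. For a time $0\le t\le n-L$ put $u=x_t^{-1}x_{t+L}$. We say that $t$ has \emph{type I} if $uF\cap F\ne\emptyset$. Failing this, it has \emph{type II} if $d(o,uo)\le r$ and $(\zeta_t^-\cdot\zeta_t^+)_o\ge30r$. All other times are \emph{bad}.

\begin{lemma}\label{lem:compact}
For $n$ in an infinite set of integers, let $\mathbf Q_n$ be a probability measure on balanced words of length $n$. Suppose that the laws of the letter in a uniformly random position form a tight family of measures on $\Mod$. Then for every $\epsilon>0$ there is a nonempty finite set $F\subset\CC$ such that, for every $L$ and all sufficiently large $r$,
$$\mathbf Q_n(\text{at most $12\epsilon n$ times are bad})\ge\tfrac12\qquad\text{for infinitely many }n.$$
\end{lemma}

\begin{proof}
We regard curves as points of the compact space $\PML$ of projective measured laminations. Call a lamination \emph{filling} if it has positive intersection number with every curve. We need two standard observations.

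First, the closure in $\PML$ of a ball about $o$ in the curve graph contains no filling lamination. To see this, pass to limits of the vertices of paths of bounded length starting at $o$. Consecutive limits have intersection number zero, and a lamination which has intersection number zero with a filling one has the same support.

Second, a non-filling $\lambda$ determines a multicurve $\Delta(\lambda)$ as follows. Among the curves having intersection number zero with $\lambda$, take those which cross no other such curve. The map $\Delta$ is Borel and equivariant. Also $\Delta(\lambda)$ is nonempty, since it contains the closed leaves of $\lambda$ and the boundaries of the domains filled by its other minimal components.

Now choose a word according to $\mathbf Q_n$, extend it by $g_j=1$ for $j>n$, and choose $\tau\in\{0,\dots,n-1\}$ uniformly and independently. The laws of
$$\big((g_{\tau+i})_{i\ge1},\ \zeta_\tau^-,\ \zeta_\tau^+\big)\in\Mod^{\mathbb N}\times\PML^2$$
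are tight. Along a subsequence they converge weakly to the law $\mathbf P$ of some $((h_i),\lambda^-,\lambda^+)$. Choose $F$ so that, for each sign,
$$\mathbf P(\lambda^\pm\text{ is not filling and }\Delta(\lambda^\pm)\not\subset F)\le\epsilon .$$

Given $L$, put $u=h_1\cdots h_L$. We have $\zeta^\pm_{t+L}=(g_{t+1}\cdots g_{t+L})^{-1}\zeta_t^\pm$, and the laws of $\tau$ and $\tau+L$ differ by at most $L/n$. So $u^{-1}\lambda^\pm$ has the same law as $\lambda^\pm$. If $\Delta(\lambda^\pm)$ and $\Delta(u^{-1}\lambda^\pm)$ both lie in $F$, then $uF\cap F\neq\emptyset$. Hence, for each sign,
$$\mathbf P(\lambda^\pm\text{ is not filling and }uF\cap F=\emptyset)\le2\epsilon .$$

Let $r$ be so large that $\mathbf P(d(o,uo)>r)\le\epsilon$, and let $\Omega$ be the closure in $\PML$ of the ball of radius $60r+2c_1$ about $o$. The event
$$\{d(o,uo)>r\}\ \cup\ \big\{uF\cap F=\emptyset\text{ and }\{\lambda^-,\lambda^+\}\cap\Omega\ne\emptyset\big\}$$
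is closed and has probability at most $5\epsilon$ under $\mathbf P$. It therefore has probability at most $6\epsilon$ for large $n$ in the subsequence. Since the words are balanced, it occurs whenever $\tau$ is bad. Markov's inequality finishes the proof.
\end{proof}

Consider a word with at most $12\epsilon n$ bad times. Some residue class $j$ modulo $L$, with $0\le j<L$, contains at most $12\epsilon n/L$ of them. Cut the word at all times in this class. We get $m=\lfloor(n-j)/L\rfloor$ inner blocks of length $L$ and two shorter outer blocks. Give each inner block the type of its starting time, and let $b\le12\epsilon n/L$ be the number of bad ones. The residue and the list of types make up the \emph{pattern} of the word. There are at most $L3^{n/L}$ patterns.

Put a weight $\nu$ on each inner block and weights $\nu',\nu''$ on the outer ones, and set
$$J(\nu)=\max\big\{\nu\{u:uF\cap F\ne\emptyset\},\ \theta^{-1}\|\nu\|_{\mathcal X}\big\}.$$
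Then the tuples of block products which occur with a given pattern have total weight at most
\begin{equation}\label{eq:pattern}
\|\nu'\|_1\,\|\nu''\|_1\,\|\nu\|_1^{\,b}\,J(\nu)^{m-b}.
\end{equation}
This is Lemma \ref{lem:key} with the following choices. For a block $[t,t+L]$ of type II use $\mathcal X$, with $A^-=A_r(\zeta_t^-)$ and $A^+=A_r(\zeta_{t+L}^+)$; Lemma \ref{lem:overlap} applies because $\zeta_t^+=u\zeta_{t+L}^+$. For all other blocks use a point, after restricting $\nu$ to $\{u:uF\cap F\ne\emptyset\}$ in type I.

\subsection{Arbitrary symmetric measures}
We first apply \eqref{eq:pattern} to convolution powers.

\begin{proof}[Proof of Theorem \ref{thm:general}]
By \eqref{eq:rho}, $\liminf(1-P_{2n})^{1/2n}\ge\rho$. Let $\beta_n$ be the probability that a $\mu$-random word of length $n$ is balanced. Cyclic permutations preserve the law of the word, so $1-P_n\le n\beta_n$ by Lemma \ref{lem:balanced}. It remains to show that the positive number $\beta=\limsup\beta_n^{1/n}$ is at most $\rho$.

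Restrict to a sequence of $n$ along which $\beta_n^{1/n}\to\beta$, and let $\mathbf Q_n$ be the law of the word conditioned on being balanced. Given $\eta>0$, choose a finite set $T\subset\Mod$ with $2\mu(\Mod\setminus T)^\eta<\beta$. The probability that at least $\eta n$ letters lie outside $T$ is at most $2^n\mu(\Mod\setminus T)^{\eta n}=o(\beta_n)$. So the $\mathbf Q_n$ satisfy the tightness hypothesis of Lemma \ref{lem:compact}.

Fix $\epsilon\in(0,1/12)$, let $F$ be given by that lemma, and choose first $L$ and then a large $r$. Take $\nu=\mu^{*L}$, and the appropriate powers of $\mu$ for $\nu'$ and $\nu''$. Testing the Markov operator on the indicator function of $F$ gives $\nu\{u:uF\cap F\ne\emptyset\}\le|F|\rho^L$. With \eqref{eq:herz} we get $J(\nu)\le\theta^{-1}|F|\rho^L$. Summing \eqref{eq:pattern} over patterns, we find that for infinitely many $n$ in our sequence
$$\tfrac12\beta_n\le L\,(3|F|/\theta)^{n/L}\,\rho^{(1-12\epsilon)n-2L}.$$
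Thus $\beta\le(3|F|/\theta)^{1/L}\rho^{1-12\epsilon}$. Since $F$ does not depend on $L$, we may let $L\to\infty$ and then $\epsilon\to0$.
\end{proof}

\subsection{Counting in balls}
Finally we apply \eqref{eq:pattern} to indicator functions of balls.

\begin{proof}[Proof of Theorem \ref{thm:balls}]
Here constants may depend on $G$ and $S$. Write $\omega=\omega(G)$, which is a limit by submultiplicativity. Let $\underline\alpha$ and $\overline\alpha$ be the lower and upper limits of $\frac1n\log N_n$.

\medskip
\noindent{\bf Upper bounds.} Restrict to a sequence of $n$ realizing $\overline\alpha$. For each non-pseudo-Anosov element of $B_n$ choose one word of length $n$ in $S\cup\{1\}$ representing it. By Lemma \ref{lem:balanced}, a single cyclic permutation makes at least $N_n/n$ of these words balanced. Let $\mathbf Q_n$ be uniform on the resulting balanced words. Apply Lemma \ref{lem:compact} with some $\epsilon>0$, and let $\nu$, $\nu'$ and $\nu''$ be the indicator function of $B_L$.

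For a given pattern, the original element is determined by the tuple of block products together with one element of $B_L$. This extra element is the initial part of the block in which the original word begins. So \eqref{eq:pattern} gives, for infinitely many $n$ in our sequence,
$$\frac{N_n}{2n}\le L\,3^{n/L}\,|B_L|^{3+12\epsilon n/L}\,J(\nu)^{n/L}.$$
Consequently, for every $L$,
\begin{equation}\label{eq:alpha}
\overline\alpha\le\frac1L\log\big(3J(\nu)\big)+\frac{12\epsilon}L\log|B_L| .
\end{equation}
The elements of $G$ taking $\gamma\in F$ to $\gamma'\in F$, if there are any, form a coset of $G_\gamma$. Together with \eqref{eq:rd} this shows that
$$J(\nu)\le\max\Big\{|F|^2\max_{\gamma\in F}|G_\gamma\cap B_{L+c}|,\ \ CL^e|B_L|^{1/2}\Big\},$$
where $c$ depends on $F$ but not on $L$. In \eqref{eq:alpha} let $L\to\infty$ and then $\epsilon\to0$. This gives the first inequality below. For the second, use $|G_\gamma\cap B_{L+c}|\le N_{L+c}$ and let $L+c$ run through a sequence realizing $\underline\alpha$.
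\begin{equation}\label{eq:two}
\overline\alpha\le\max\Big\{\frac\omega2,\ \sup_\gamma\omega(G_\gamma)\Big\},\qquad\overline\alpha\le\max\Big\{\frac\omega2,\ \underline\alpha\Big\}.
\end{equation}

\medskip
\noindent{\bf Lower bounds.} Clearly $\overline\alpha\ge\omega(G_\gamma)$ for every $\gamma$. By \eqref{eq:two}, the theorem will follow once we know that $\underline\alpha\ge\omega/2$. This is trivial if $G$ has no pseudo-Anosov element, so let $\varphi\in G$ be one. Let $h\in G$ be reducible of infinite order, and let $\gamma$ be a curve of its canonical reduction system, which is nonempty \cite[Chapter 13]{FM}.

The products $(\varphi^m\gamma\cdot\varphi^{-m}\gamma)_\gamma$ are bounded independently of $m$. So there is $c$, independent of $m$, such that every $u\in G$ satisfies $(\gamma\cdot u\psi\gamma)_{u\gamma}\le c$ for some $\psi\in\{\varphi^m,\varphi^{-m}\}$. Suppose that $u$ and $u'$ satisfy this with the same $\psi$ and that $u\psi\gamma=u'\psi\gamma$. Then $u\gamma$ and $u'\gamma$ both lie near $[\gamma,u\psi\gamma]$, at the same distance from $u\psi\gamma$. Thus $u^{-1}u'$ fixes $\psi\gamma$ and moves $\gamma$ by an amount bounded independently of $m$. If we fix a large $m$, acylindricity bounds the number of such $u'$ for each $u$.

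It follows that $|B_{n+c'}\gamma|\ge|B_n|/C$ for some $c'$ and all $n$. The curve $v\gamma$ belongs to the canonical reduction system of $vhv^{-1}$, which has at most $\xi$ curves. So the conjugates $vhv^{-1}$ with $v\in B_{n+c'}$ number at least $|B_n|/(C\xi)$. They are reducible and have length at most $2n+c''$ for some $c''$. Hence $\underline\alpha\ge\omega/2$.
\end{proof}

\end{document}
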